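\documentclass[letterpaper,12pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[subsubsection]{Example}
\newtheorem{remark}[subsubsection]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\kk}{\mathbf k}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
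\newcommand{\Top}{\mathit{Top}}
\newcommand{\gp}{\mathrm{gp}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Alg}{\operatorname{Alg}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Fun}{\operatorname{Fun}}
\newcommand{\Free}{\operatorname{Free}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Ex}{\mathrm{Ex}}
\newcommand{\Pt}{\mathrm{Pt}}
\newcommand{\cok}{\operatorname{cok}}
\newcommand{\wh}{\widehat}

\begin{document}
\title{Little discs operads are stable invariants of sphere bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}{\small
\textbf{Abstract.}
When higher Hochschild homology is extended from commutative algebras to $E_n$-algebras, the tangent bundle of a manifold enters through a bundle of little discs operads. We show that, over a finite complex of dimension at most $n-2$, the little discs operad of an orientable rank $n$ vector bundle depends only on the stable spherical fibration. This holds after completion at any prime, including $2$, and integrally in any finite range of arities. At odd primes we also show that every oriented stable spherical fibration over a finite complex of dimension at most $n$ comes from a bundle of completed little $n$-discs operads.}
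\end{quote}

Dundas and Tenti \cite{DT} discovered that higher Hochschild homology sees more of a space than its stable homotopy type. The question of which commutative coefficients nevertheless give stable invariants is pursued in \cite{LR} and \cite{HKLRZ}, and for $H\F_p$ in \cite{Zha} and \cite{Stab}.

For factorization homology, the noncommutative form of the construction, there is a second stability question. The space is now an $n$-manifold $M$, and the coefficients are algebras over the family of little discs operads $E_{T_xM}$ (see \cite{AF} and \cite[\S5.4.5]{HA}). How much of the tangent bundle does this family remember?

Theorem~\ref{theo:main} shows that here stable invariance does hold. Up to two dimensions below the rank, the operad remembers the stable spherical fibration and nothing else. Moreover, every equivalence of spherical fibrations is realized by the operads. Theorem~\ref{theo:exist} shows that at odd primes no vector bundle is needed to begin with. Consequences for automorphisms of $E_n$ and for factorization algebras are collected in Section~\ref{sec:fact}.

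The closest earlier result we know of is that of Khoroshkin and Willwacher \cite{KW}, who determined the action of $SO(n)$ on $E_n$ with real coefficients. Our method descends from Sullivan's proof of the Adams conjecture by Galois symmetry \cite{Su} and its infinite loop form \cite{Fr}. Galois actions on completed little discs operads and on configuration categories of varieties are constructed in \cite{Ho}, \cite{BH} and \cite{BHK}. They apply naturally to complex vector spaces. In odd dimensions one meets the difficulty, pointed out in \cite{BCH}, that Galois elements do not commute with complex conjugation. We get around it by viewing $\R^3$ as the cone on the projective line. By a theorem of Priddy \cite{Pr}, this one extra example accounts for everything that is missing at the prime $2$.

\section{Little discs}
\label{sec:discs}

We work with $\infty$-categories, so limits, colimits and automorphism groups are derived. Given a prime $p$, we write $\wh X$ for the componentwise $p$-completion of a space $X$. As usual $QX=\Omega^\infty\Sigma^\infty X$, $\Top(n)$ is the group of homeomorphisms of $\R^n$, and $BG$ classifies stable spherical fibrations. Classifying spaces and their quotients carry the Whitney sum infinite loop structures, and their $p$-complete spectra are written in lower case.

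Let $E_V$ be the little discs operad of an inner product space $V$, with contractible spaces in arities $0$ and $1$. Let $E_V^{\le k}$ be its truncation to arities at most $k$ and, for $\dim V\ge3$, let $\wh E_V$ be its aritywise completion. We use the same notation fibrewise when $V$ is a vector bundle. Since $E_V(2)\simeq S(V)$, an equivalence of bundles of operads induces an equivalence of sphere bundles.

\subsection{What does the operad remember?}

Two observations point in opposite directions.

\begin{ex}
By duality, $\Sigma^\infty_+E_V(k)$ is the spectrum of stable maps from $(S^V)^{\wedge k}/\Delta$ to $(S^V)^{\wedge k}$, where $\Delta$ is the fat diagonal. These quotients are the building blocks of the higher Hochschild homology of $S^V$ with square zero coefficients, and are homotopy functors of $S^V$. So the suspension spectrum of each arity sees only the sphere bundle. This says nothing about the spaces $E_V(k)$ themselves.
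\end{ex}

\begin{ex}
A fibre homotopy equivalence need not be injective, and so does not act on configurations. The maps that visibly do act are the fibrewise homeomorphisms, and by Novikov's theorem these preserve the rational Pontryagin classes. Stable fibre homotopy equivalences do not.
\end{ex}

\subsection{Classical input}
\label{sec:input}

Let $q=3$ if $p=2$, and let $q$ be an integer which topologically generates $\Z_p^\times$ if $p$ is odd. We will use the following facts.
\begin{enumerate}
\item[(a)] The maps $BO(m)\to BO(m+1)$ and $B\Top(m)\to B\Top(m+1)$ are $m$-connected (\cite[Essay V, \S5]{KS}, \cite[\S8.7]{FQ}).
\item[(b)] There is a splitting $\wh{G/O}\simeq\wh{BSO}\times\cok J$ under which the map to $\wh{BSO}$ is $\psi^q-1$ on the first factor and trivial on the second. The homotopy groups of $\cok J$ are finite. For odd $p$, the space $\cok J$ is $K$-acyclic and $\wh{G/\Top}\simeq\wh{BSO}$ \cite[Chapters 4 and 5]{MM}, so that $g/top\simeq bso$ by \cite{AP}.
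\item[(c)] The infinite loop map $QBO(2)\to BO$ extending the inclusion has a section \cite{Be}.
\item[(d)] Let $D_8$ be the dihedral group of order $8$. There is a based map $\delta\colon BD_8\to SG$ whose infinite loop extension $QBD_8\to SG$ has a section at the prime $2$ \cite{Pr}.
\end{enumerate}

\section{Stable invariance}
\label{sec:main}

\begin{theo}\label{theo:main}
Let $n\ge3$, let $V$ and $W$ be orientable rank $n$ vector bundles over a finite complex $K$ of dimension at most $n-2$, and let $f$ be a stable fibre homotopy equivalence from $S(V)$ to $S(W)$. Then, up to homotopy, $f$ is induced by
\begin{enumerate}
\item a fibrewise equivalence of operads $\wh E_V\simeq\wh E_W$, for every prime $p$, and
\item a fibrewise equivalence of truncated operads $E_V^{\le k}\simeq E_W^{\le k}$, for every $k\ge2$.
\end{enumerate}
\end{theo}

The bound $n-2$ cannot be raised to $n$: for even $n$ the tangent bundle of $S^n$ is stably trivial, but its sphere bundle has no section.

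\begin{theo}\label{theo:exist}
Let $p$ be odd and $n\ge3$. Every oriented stable spherical fibration over a finite complex of dimension at most $n$ is, after $p$-completion, the stabilization of the arity two part of a bundle of operads with fibre $\wh E_n$.
\end{theo}

The possible pairs $(W,f)$ are classified by maps $K\to G/O$, and the proof of Theorem~\ref{theo:main} has three stages:
\begin{enumerate}
\item Galois symmetry gives equivalences of operads over $BU(r)$ and over $BSO(3)$;
\item all classes generated by these under the infinite loop structure can be realized in rank $\dim K+2$;
\item these classes, together with those coming from homeomorphisms, exhaust $G/O$.
\end{enumerate}
Subsection~\ref{sec:sheaves} sets up a substitute for $\wh E_V$ on which products, cones and field automorphisms are all easy to define. The first stage is carried out in Subsection~\ref{sec:galois}, the second in Subsection~\ref{sec:rank}, and the third in Subsections~\ref{sec:two} and~\ref{sec:odd}. The two theorems are then proved in Subsections~\ref{sec:vb} and~\ref{sec:sph}.

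\subsection{Sheaves on the powers of a space}
\label{sec:sheaves}

Let $\kk=\overline\F_p$, let $C^*$ denote cochains with coefficients in $\kk$, and let $\Perf$ denote perfect $\kk$-modules. Mandell's theorem \cite{Ma} says that the space of $E_\infty$-$\kk$-algebra maps $C^*S\to\kk$ is $\wh S$, provided $S$ has finitely many components, each nilpotent of finite type.

By a \emph{tensor category} we mean a small, stable, idempotent complete, $\kk$-linear symmetric monoidal $\infty$-category. For a finite poset $P$, put $\cD(P)=\Fun(P,\Perf)$. Let $Y\to P$ be a semialgebraic stratification of a semialgebraic set, upward closed subsets of $P$ being open. Let $\cD(Y,P)$ be the thick subcategory of the derived category of sheaves on $Y$ generated by the image of $\cD(P)$. Equivalently, it is generated by the constant sheaves on the strata, extended by zero. These tensor categories have two standard properties.

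First, the K\"unneth formula gives
$$\cD(Y,P)\otimes\cD(Y',P')\simeq\cD(Y\times Y',P\times P').$$
Indeed, we may take as generators the sheaves $\kk_U$ for $U$ an open union of strata, and $\Hom(\kk_U,\kk_{U'})=C^*(U,U\setminus U')$. In particular, multiplying $Y$ by an unstratified simplex does not change $\cD(Y,P)$.

Second, for an algebraically stratified complex variety, $\cD(Y,P)$ agrees with its analogue in the \'etale topology, by Artin's comparison theorem \cite[XVI, \S4]{SGA}. It is therefore functorial for stratified maps of schemes, whether or not they are $\C$-linear.

For a finite set $I$ let $\Pi_I$ be the poset of partitions of $I$, finer partitions being larger. A \emph{diagonal system} is a functor $I\mapsto\cA_I$ from finite sets to tensor categories, together with natural tensor functors $\cD(\Pi_I)\to\cA_I$ whose images generate. Stratifying $X^I$ by the coincidences among the coordinates gives the basic example
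$$\cD(X)_I=\cD(X^I,\Pi_I),$$
which is contravariant for injective maps of $X$ and isotopies between them.

Common refinement makes $I\mapsto\Pi_I$ a diagram of commutative monoids. Hence diagonal systems form a symmetric monoidal $\infty$-category, in which $(\cA\otimes\cA')_I$ is the thick subcategory generated by the image of
$$\cD(\Pi_I)\to\cD(\Pi_I\times\Pi_I)\to\cA_I\otimes\cA'_I.$$
Two points of a product coincide when both of their coordinates do. So, by the K\"unneth formula, $X\mapsto\cD(X)$ is symmetric monoidal.

\begin{lemma}\label{lem:operad}
For $n\ge3$ there is a map $B\Aut\cD(\R^n)\to B\Aut\wh E_n$ whose restriction to $BO(n)$ classifies the usual action.
\end{lemma}

\begin{proof}
Let $\Ex_I$ be the exit path category of $(\R^n)^I$. The strata $Y_\pi$ are configuration spaces of $\R^n$, and so are simply connected. A nonempty mapping space $\Ex_I(x,y)$ is the fibre of a map from a product of such spaces (the stratum of $y$ near $x$) to another such space (the whole stratum of $y$). It is therefore connected, nilpotent and of finite type. Local systems of perfect complexes on a simply connected space are generated by the constant one, so \cite[Theorem A.9.3]{HA} gives $\cD(\R^n)_I=\Fun(\Ex_I,\Perf)$.

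Let $\Pt_I$ be the $\infty$-category of tensor functors $\cD(\R^n)_I\to\Perf$. We claim that the stalk functor $\Ex_I\to\Pt_I$, $x\mapsto x^*$, is $p$-completion on the space of objects and on all mapping spaces.

The sheaves $\kk_{Y_\pi}$ have pairwise trivial tensor products, and the unit is an iterated extension of them. So an object of $\Pt_I$ is nonzero on exactly one of them. It then factors through the corresponding Verdier quotient $\Fun(Y_\pi,\Perf)$, which is the category of perfect $C^*Y_\pi$-modules. Mandell's theorem gives the claim for objects.

For morphisms, pass to ind-objects, where $y^*$ has a lax monoidal right adjoint $y_*$ which preserves colimits. Monoidal transformations $x^*\to y^*$ correspond to lax monoidal transformations $x^*y_*\to\mathrm{id}$, that is, to algebra maps $x^*y_*\kk\to\kk$. The right Kan extension of $\kk$ from $y$ is the functor $C^*\Ex_I(-,y)$. Its cohomological truncations $\tau^{\le m}$ take values in $\Perf$, and maps out of a bounded object commute with their colimit. So they form the ind-object $y_*\kk$, and $x^*y_*\kk=C^*\Ex_I(x,y)$. Mandell's theorem now proves the claim.

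The configuration category of $\R^n$ is constructed functorially from the diagram $I\mapsto(\Ex_I\to\Pi_I)$. An object is a set $I$ with a point $x$ in the open stratum. A morphism from $(I,x)$ to $(J,y)$ is a map $g\colon I\to J$ with an exit path from $y\circ g$ to $x$ \cite[\S3]{BW}. By the claim, the same construction applied to $I\mapsto\Pt_I$ has as its nerve the degreewise completion of the nerve of the configuration category.

Finally, by \cite[\S7]{BW}, there is a fully faithful functor from operads with contractible spaces in arities $0$ and $1$ to categories over finite sets, which sends $E_V$ to the configuration category of $V$. The spaces in the nerve are disjoint unions of finite products of spaces of operations, so this functor commutes with completion. Thus $\wh E_n$ has been recovered functorially from $\cD(\R^n)$, and all identifications are natural for isometries.
\end{proof}

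Let $\Pic$ be the space of invertible $p$-complete spectra. The universal cover of its unit component is $\wh{BSG}$.

\begin{lemma}\label{lem:J}
There is an $E_\infty$-map $J\colon\coprod_nB\Aut\cD(\R^n)\to\Pic$ which restricts to the usual $J$-homomorphism on $\coprod_nB\Top(n)$. For $n\ge3$ it is given by the action on the unreduced suspension of $\wh E_n(2)$.
\end{lemma}

\begin{proof}
Let $\kk_\Delta\in\cD(\Pi_{\{1,2\}})$ be the constant sheaf on the closed point. The isomorphism $\kk_\Delta\cong\kk_\Delta\otimes\kk_\Delta$ makes $\Hom(\kk_\Delta,1)$, formed in $\cA_{\{1,2\}}$, a nonunital $E_\infty$-algebra. It is a symmetric monoidal functor of $\cA$, because common refinement pulls $\kk_\Delta$ back to $\kk_\Delta\boxtimes\kk_\Delta$. For $\cA=\cD(V)$ it is $\widetilde C^*(S^V)$.

Take the pointed space of algebra maps to $\kk$, and then its completed suspension spectrum. This is lax monoidal in $\cA$, and by Mandell's theorem it is strong monoidal on the objects $\cD(V)$, with value $\wh S^V$. The last assertion holds because $\Hom(\kk_\Delta,1)$ is the fibre of the map from $\kk$ to the cochains on the open stratum.
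\end{proof}

Replacing each component $BH$ of a space by $B\wh H$ is a localization which preserves finite products, and so preserves $E_\infty$-structures. Let $\cV=\coprod_nBO(n)$, and let $\wh\cV$, $\cT$ and $\cK$ be the localizations of $\cV$, $\coprod_nB\Top(n)$ and $\coprod_nB\Aut\cD(\R^n)$. The spaces $\Pic$ and $B\Aut\wh E_n$ are already local, since their loop spaces are unions of components of limits of $p$-complete spaces. So we have $E_\infty$-maps
$$\cV\to\wh\cV\to\cT\to\cK\xrightarrow{J}\Pic$$
and maps $\cK_n\to B\Aut\wh E_n$, where the subscript indicates the rank.

\subsection{Galois symmetry}
\label{sec:galois}

Let $\cR=\wh\cV\times_\cK\wh\cV$. This is the $E_\infty$-space of triples $(V,W,\theta)$, with $\theta$ a path from $\cD(V)$ to $\cD(W)$ in $\cK$. We map $\cV$ to $\cR$ by $V\mapsto(V,V,\mathrm{id})$. Let $\cU=\coprod_rBU(r)$, and let $L$ and $\xi$ be the tautological bundles over $BU(1)=BSO(2)$ and $BSO(3)$.

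\begin{prop}\label{prop:galois}
There are an $E_\infty$-map $\upsilon\colon\cU\to\cR$ and a map $\tau\colon BSO(3)\to\cR_3$, whose first coordinates are the tautological real bundles, with the following properties.
\begin{enumerate}
\item Over $BSO(2)$, the isomorphism $\xi\cong L\oplus\R$ extends to a homotopy $\tau\simeq\upsilon+\R$.
\item Over $BU(1)$ the second coordinate of $\upsilon$ is $L^q$, and $\upsilon(\C)=(\C,\C,\sigma)$ where $J\sigma$ has degree $q^{\pm1}$.
\item If $P$ is a finite subgroup of $PGL_2(\Q)$, then the restriction of $\tau$ along $BP\to BPGL_2(\C)\simeq BSO(3)$ has the form $(\xi,\xi,\theta)$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Algebraic families.} For a variety $S$ over $\Q$, let $S^\flat$ be the space of algebra maps $C^*S(\C)\to\kk$. This functor preserves finite products, and $\Aut(\C)$ acts on it by the comparison theorem. The action on $\pi_1\mathbb G_m^\flat=\Z_p$ is through the cyclotomic character. Choose $\sigma\in\Aut(\C)$ acting there by $q$.

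Let $W\to S$ be a trivializable vector bundle. Its fibrewise powers define a $C^*S(\C)$-linear diagonal system, which is $C^*S(\C)\otimes\cD(\C^r)$ in any trivialization. Base change gives a map $S^\flat\to\cK$. By the K\"unneth formula,
$$(S,W)\longmapsto(S^\flat\to\cK)$$
is a symmetric monoidal functor from the category of such pairs, with pullback squares as morphisms and external sum as product, to spaces over $\cK$. All the schemes, strata and maps involved are defined over $\Q$, so $\sigma$ gives a monoidal automorphism of this functor.

Its colimit is therefore an $E_\infty$-space over $\cK$ with an automorphism $\psi$ over $\cK$. The indexing category is the category of elements of the presheaf $S\mapsto\coprod_rBGL_r(S)$, which is the realization of the bar constructions on the representable presheaves $GL_r$. So the colimit is $\coprod_rB(GL_r^\flat)=\coprod_rB\wh{U(r)}$. Precomposing with the evaluation maps $S(\C)\to S^\flat$ shows that its map to the local space $\cK$ is the evident one, through $\wh\cV$. We let $\upsilon(W)$ consist of $W$, $\psi W$ and the path between them in $\cK$.

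Property 2 holds by the choice of $\sigma$ and because $J(\C)$ is the suspension of $\mathbb G_m^\flat$.

Forgetting about sums, the same argument applies to any linear algebraic group $H$ over $\Q$ acting on a variety $X$ over $\Q$. It gives an automorphism $\psi$ of $B\wh{H(\C)}$ and an equivalence of families
\begin{equation}\label{eq:galois}
\cD(X(\C))\simeq\psi^*\cD(X(\C)),
\end{equation}
naturally for homomorphisms and equivariant open embeddings. We want to take $PGL_2$ acting on $\PP^1$ and pass to the cone.

\emph{Cones.} This step is a form of the Alexander trick; compare \cite{BW}. Let $X$ be compact, with open cone $CX$. For $I''\subseteq I'\subseteq I$ consider the proper map
$$[0,\infty)^{I''}\times X^{I'}\longrightarrow(CX)^I$$
whose $i$th coordinate is $r_ix_i$ for $i\in I''$ and the cone point otherwise. The sources form a finite diagram, in which $I''$ grows by extension by zero and $I'$ shrinks by projection.

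Consider a point of $(CX)^I$, and let $I_0$ be the set of its coordinates away from the cone point. The fibre over it is $X^{I'\setminus I_0}$ if $I''\supseteq I_0$, and is empty otherwise. On the pairs with $I''\supseteq I_0$, the functor $(I'',I')\mapsto I'$ has a left adjoint, so it is cofinal, and its target has the terminal object $I_0$. Hence the homotopy colimit of the fibres is a point. By proper base change, pullback of bounded complexes of sheaves from $(CX)^I$ to the diagram is fully faithful.

Stratify $[0,\infty)^{I''}$ by the poset $F_{I''}$ of order relations among the coordinates and $0$. The maps above cover poset maps $F_{I''}\times\Pi_{I'}\to\Pi_I$ which do not depend on $X$. So for any diagonal system $\cA$ we may define $(C\cA)_I$ as the thick subcategory generated by $\cD(\Pi_I)$ in
$$\lim_{I''\subseteq I'\subseteq I}\ \cD\big([0,\infty)^{I''},F_{I''}\big)\otimes\cA_{I'}.$$
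This is functorial in $I$, by taking preimages of $I''$ and $I'$. We obtain an endofunctor $C$ of diagonal systems with $C\cD(X)\simeq\cD(CX)$, naturally in $X$. Restricting to $I''=I'=I$ and to positive radii gives a natural map $C\cA\to\cA\otimes\cD((0,\infty))$, which for $\cA=\cD(X)$ is restriction to the complement of the cone point.

Apply $C$ to \eqref{eq:galois} for $PGL_2$ acting on $\PP^1$. Since $SO(3)\simeq PGL_2(\C)$ and the cone on $\PP^1(\C)=S^2$ is the standard representation, we obtain a triple $\tau=(\xi,\psi^*\xi,\theta)$.

Over the diagonal torus, naturality shows that the composite
$$C\cD(\PP^1(\C))\to\cD(\PP^1(\C))\otimes\cD((0,\infty))\to\cD(\C)\otimes\cD((0,\infty))$$
commutes with the equivalences \eqref{eq:galois}. It is induced by an $SO(2)$-equivariant smooth open embedding $\C\times\R\to\R^3$, which is equivariantly isotopic to a linear isometry. This proves 1. Property 3 follows from naturality for the constant group scheme $P$, since $\sigma$ acts trivially on $P^\flat=P$.
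\end{proof}

\subsection{Controlling the rank}
\label{sec:rank}

Let $\cG$ be the fibre of the infinite loop map $J\colon\wh\cV^\gp\to\Pic$. Its unit component is $\wh{G/O}$, and $\pi_0\cG=\Z_p^\times/\pm1$. A triple $(V,W,\theta)$ has a \emph{difference class} $(W-V,J\theta)$, and this defines an $E_\infty$-map $\cR\to\cG$ which is trivial on $\cV$.

Let $\cB$ be the pushout of $E_\infty$-spaces
$$\cV\times\cU\longleftarrow\Free(BSO(2))\longrightarrow\Free(BSO(3)),$$
where the left hand map is given by $(\R,L)$. Proposition~\ref{prop:galois} provides an $E_\infty$-map $\beta\colon\cB\to\cR$. Taking underlying real vector spaces is a retraction $\cB\to\cV$, so $\cB^\gp\simeq\cV^\gp\times\cN$ with $\cN=\cB^\gp/\cV^\gp$. The spectrum of $\cN$ is the pushout of $\Sigma^\infty_+BSO(3)$ and connective complex $K$-theory under $\Sigma^\infty_+BSO(2)$. Thus $\pi_0\cN=\Z$ and the unit component $\cN_0$ is simply connected. The difference class induces an infinite loop map
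$$\nu\colon\cN\to\cG.$$
Let $A(n)$ be the identity component of $\Aut\wh E_n$.

\begin{prop}\label{prop:rank}
Let $n\ge3$ and $\dim K\le n-2$. Given maps $V\colon K\to\wh{BSO}$ and $y\colon K\to\wh\cN_0$, there is a map
$$K\longrightarrow\wh{BSO(n)}\times_{BA(n)}\wh{BSO(n)}$$
whose first coordinate is stably $V$ and whose difference class is $\nu y$.
\end{prop}

\begin{proof}
Give $BO(m)$, $BU(b)$ and $BSO(3)$ the bidegrees $(m,0)$, $(2b,b)$ and $(3,1)$. This decomposes $\cB$ into components $\cB_{d,r}$, where $d$ is the rank. Write $\cB_d=\coprod_r\cB_{d,r}$. Consider the points $s=\C\in\cB_{2,1}$ and $t=\R^2\in\cB_{2,0}$, and let $Z_d$ be the homotopy coequalizer of $s,t\colon\cB_{d-2}\rightrightarrows\cB_d$. In other words, $Z_d$ is the homotopy colimit of
$$\cB_{d,0}\xleftarrow{\,t\,}\cB_{d-2,0}\xrightarrow{\,s\,}\cB_{d,1}\xleftarrow{\,t\,}\cB_{d-2,1}\xrightarrow{\,s\,}\cB_{d,2}\longleftarrow\cdots.$$

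\emph{Connectivity.} The pushout $\cB$ has the usual filtration by $\cV\times\cU$-modules, whose $a$th stage attaches the pair $\cV\times\cU\times(BSO(3),BSO(2))^a_{h\Sigma_a}$. Filtering also along the zigzag, we see that $Z_d$ is built from the pairs
$$BO(m)\times\big(BU(b),BU(b-1)\big)\times\big(BSO(3),BSO(2)\big)^a_{h\Sigma_a},\qquad m+2b+3a=d,$$
where classifying spaces with negative index are empty. The last two factors have relative cells only in dimensions at least $2b$ and $3a$. For $d\ge1$ it follows that $\pi_1Z_d$ is generated by $\pi_1BO(d)=\Z/2$, and this class is detected by the orientation.

Adding $\R$ gives a map $Z_d\to Z_{d+1}$. Its relative homology is built from the same pairs with $BO(m)$ replaced by $(BO(m+1),BO(m))$, for $m\ge-1$. These have cells only in dimensions at least $m+1+2b+3a=d+1$. As this applies with local coefficients, $Z_d\to Z_{d+1}$ is $d$-connected.

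The monoid $\pi_0\cB$ is generated by $\R$ and $s$, and the telescopes for these elements have abelian fundamental groups. So the group completion theorem identifies the colimit of the $Z_d$ with the unit component of $\cB^\gp$. We have thus obtained a $d$-connected map
\begin{equation}\label{eq:Z}
Z_d\longrightarrow BO\times\cN_0,
\end{equation}
given on $\cB_{d,r}$ by $x\mapsto x-r(s-t)-\R^d$.

\emph{Normalizing the degree.} Put $c_r=(\C,\C,\sigma^{-r})\in\cR_2$. Interchanging the factors of $\C\times\C$ is isotopic to the identity, so $\sigma\otimes1\simeq1\otimes\sigma$. Hence $\sigma\otimes\sigma^{-r-1}\simeq1\otimes\sigma^{-r}$, and we may choose paths
\begin{equation}\label{eq:paths}
\beta(s)+c_{r+1}\simeq\beta(t)+c_r
\end{equation}
in $\cR_4$. They glue the maps $x\mapsto\beta(x)+c_r$ on $\cB_{d,r}$ to a map $Z_d\to\cR_{d+2}$; a zigzag requires no further coherence. In a grouplike $E_\infty$-space, a sequence of points $c_r$ with paths \eqref{eq:paths} is determined by $c_0$ up to contractible choice. So the composite $Z_d\to\cR_{d+2}\to\wh\cV^\gp\times\cG$ agrees, up to a trivial summand, with \eqref{eq:Z} followed by $\mathrm{id}\times\nu$.

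Now take $d=n-2$. The base point of $Z_d$ goes to $(\R^n,\R^n,\mathrm{id})$. By Lemma~\ref{lem:operad}, the universal cover $\widetilde Z_d$ therefore maps to $\wh{BSO(n)}\times_{BA(n)}\wh{BSO(n)}$. This target is $p$-complete, so the map extends to the completion of $\widetilde Z_d$. That completion has an $(n-2)$-connected map to $\wh{BSO}\times\wh\cN_0$, along which we may lift $(V,y)$.
\end{proof}

\subsection{The prime $2$}
\label{sec:two}

The next argument uses $\tau$ in the role played by the $O(2)$-equivariant map $z\mapsto z^3$ in the work of Brumfiel and Madsen \cite{BM} and Priddy \cite{Pr}.

\begin{lemma}\label{lem:SG}
For $p=2$, the map $SG\to\wh{G/O}$ factors through $\nu\colon\wh\cN_0\to\wh{G/O}$.
\end{lemma}

\begin{proof}
Both maps are infinite loop maps. By \ref{sec:input}(d) it is enough to lift the composite of the first with $\delta\colon BD_8\to SG$.

Let $P$ be a finite $2$-group with Burnside ring $\mathrm B(P)$. By the Segal conjecture \cite{C1}, $[BP,\Omega\Pic]$ is the group of units of $\mathrm B(P)\otimes\Z_2$. A unit $u$ is determined by its degrees on fixed points, which we write as
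$$\deg u^H=\pm3^{e_u(H)},\qquad e_u(H)\in\Z_2,\quad H\le P.$$
Call $u$ \emph{realizable} if its image in $[BP,\cG]$ comes from $[BP,\cN]$. Since $\nu$ is an infinite loop map, the realizable units form subgroups which are closed under pullback and transfer. The transfer from $P'\le P$ is the multiplicative norm, and sends $e_u$ to
\begin{equation}\label{eq:norm}
H\longmapsto\sum_{HgP'\in H\backslash P/P'}e_u(g^{-1}Hg\cap P').
\end{equation}

Suppose that $P\subset PGL_2(\Q)$. Proposition~\ref{prop:galois}(3) gives a realizable unit $u=J\theta$. By Lemma~\ref{lem:J} it is the suspension of a self-equivalence of $\wh{S(\xi)}$ over $BP$, where $\xi$ is a faithful representation $P\to SO(3)$. The Sullivan conjecture \cite{C2} says that the $H$-homotopy fixed points of $\wh{S(\xi)}$ are the completion of $S(\xi)^H$. So our self-equivalence is genuinely equivariant, and $\deg u^H$ is its degree on the suspension of $\wh{S(\xi)^H}$. For $H\ne1$ the set $S(\xi)^H$ is empty or has two points, so this degree is $\pm1$. For $H=1$ it is $\pm3^{\pm1}$, by parts 1 and 2 of Proposition~\ref{prop:galois}. Hence \emph{the characteristic function of the trivial subgroup is $e_u$ for a realizable $u$.}

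The transformations $z\mapsto-z$ and $z\mapsto(1+z)/(1-z)$ generate a copy of $D_8$ in $PGL_2(\Q)$, and every subquotient of $D_8$ embeds in $D_8$. Now $D_8$ has eight conjugacy classes of subgroups, six of them normal. For a normal subgroup $N$, pulling back from $D_8/N$ realizes the function which is $1$ if $H\le N$ and $0$ otherwise. The other two classes are generated by noncentral involutions $a$. Let $P'$ be the four-group not containing $a$. By \eqref{eq:norm}, transfer from $P'$ realizes the function which is $2$ on the trivial subgroup, $1$ on the conjugates of $\langle a\rangle$ and $0$ elsewhere. These eight functions form a unitriangular basis. So every integer valued function on conjugacy classes of subgroups is $e_u$ for a realizable $u$.

If $e_u(1)=0$, then a realizable $u$ comes from $\cN_0$, because $\pi_0\nu$ is injective. Since $e_\delta(1)=0$, we may write
$$\delta=\varepsilon\prod_iu_i^{m_i},\qquad m_i\in\Z_2,$$
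where the $u_i$ come from $\cN_0$ and $e_\varepsilon=0$. Homomorphisms of $2$-complete abelian groups are $\Z_2$-linear, so the product comes from $[BD_8,\wh\cN_0]$. All degrees of $\varepsilon$ are $\pm1$, so $\varepsilon$ is a unit of $\mathrm B(D_8)$ itself. By Tornehave's theorem (see \cite{Ya}), every unit of the Burnside ring of a $2$-group is represented by $-\mathrm{id}$ on a real representation. Thus $\varepsilon$ comes from a map to $O$, and vanishes in $\cG$.
\end{proof}

\begin{cor}\label{cor:two}
For $p=2$ and $K$ finite, $\nu\colon[K,\wh\cN_0]\to[K,\wh{G/O}]$ is surjective.
\end{cor}

\begin{proof}
Let $\bar\xi\colon QBSO(3)\to BSO$ be the infinite loop extension of $\xi-3$. On $BO(2)$, the bundle $\xi$ is the sum of the tautological bundle and its determinant. So, using the section in \ref{sec:input}(c), the composite
$$BSO\to BO\to QBO(2)\to QBSO(3)\xrightarrow{\bar\xi}BSO$$
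differs from the identity by a class in $KO(BSO)$ which factors through $Q\R P^\infty$. This class is zero, since $KO(BSO)$ is detected on maximal tori by the Atiyah--Segal theorem, and hence in rational cohomology. So $\bar\xi$ has a section.

The composite $QBSO(3)\to\cN_0\to\wh{G/O}\to\wh{BSO}$ is $(\psi^3-1)\bar\xi$. Indeed, both are infinite loop maps, they agree on $BSO(2)$ by Proposition~\ref{prop:galois}, and $KO(BSO(3);\Z_2)$ injects into $KO(BSO(2);\Z_2)$.

By \ref{sec:input}(b), any $z\in[K,\wh{G/O}]$ maps into the image of $\psi^3-1$. So after subtracting an element in the image of $\nu$ we may assume that $z$ comes from $\wh{SG}$, and then Lemma~\ref{lem:SG} applies.
\end{proof}

\subsection{Odd primes}
\label{sec:odd}

Here homeomorphisms take care of $\cok J$. Restricting $\nu$ to $\cU$ gives a map of spectra $bu\to g/o$, also called $\nu$.

\begin{lemma}\label{lem:odd}
For odd $p$, the map $\pi\colon g/o\to g/top$ factors through $\pi\nu\colon bu\to g/top$.
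\end{lemma}

\begin{proof}
Let $\alpha\colon bso\to g/o$ be half of complexification followed by $\nu$. The map $\Sigma^\infty\C P^\infty\to bu$ is onto on homotopy groups up to finite index after completion. So Proposition~\ref{prop:galois}(2) shows that $\alpha$ lifts $\psi^q-1$ on homotopy groups. Since $\psi^q-1$ is injective on $\pi_*bso$, it follows that $\Omega^\infty\alpha$ composed with the first projection in \ref{sec:input}(b) is an equivalence.

Hence the cofibre of $\alpha$ is a connective spectrum with infinite loop space $\cok J$. This space is $K$-acyclic, and therefore so are all its deloopings. Thus $\alpha$ is a $K(1)$-equivalence. The spectrum $g/o$ is $3$-connected, and $bso$ and $g/top$ are the $3$-connected covers of their $K(1)$-localizations. So there is a map
$$\rho\colon g/o\longrightarrow\tau_{\ge4}L_{K(1)}(g/o)\simeq bso$$
which is $K(1)$-locally inverse to $\alpha$, and $\pi\simeq\pi\alpha\rho$.
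\end{proof}

\subsection{Vector bundles}
\label{sec:vb}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
We may assume that $K$ is connected, and orient $V$ and $W$ so that $f$ has degree one.

\emph{Part 1.} Let $\Lambda$ be the set of homotopy classes of lifts of $S(V)\colon K\to\wh{BSG}$ to $\wh{BSO}$. It is a torsor under $[K,\wh{G/O}]$, and contains $V$ and $(W,f)$. By \ref{sec:input}(a), $\Lambda$ is also the set of classes of lifts to $\wh{BSO(n)}$. The sequence
$$\wh{BSO(n)}\to\wh{BS\Top(n)}\to BA(n)\to\wh{BSG}$$
thus defines a function from $\Lambda$ to the set of classes of lifts to $BA(n)$. We must show that this function is constant.

The elements $z\in[K,\wh{G/O}]$ such that $\lambda$ and $\lambda+z$ have the same image for every $\lambda\in\Lambda$ form a subgroup. By Proposition~\ref{prop:rank} it contains the image of $\nu$. It also contains the kernel of the map to $[K,\wh{G/\Top}]$, since lifts which agree in $\wh{BS\Top}$ agree in $\wh{BS\Top(n)}$ by \ref{sec:input}(a). It is therefore the whole group, by Corollary~\ref{cor:two} if $p=2$ and by Lemma~\ref{lem:odd} if $p$ is odd.

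\emph{Part 2.} Let $A^k(n)$ be the identity component of $\Aut E_n^{\le k}$. Extending an operad map from $E_n$ to an operad $\mathcal P$ over arity $j$ is a $\Sigma_j$-equivariant lifting problem \cite{GW}. On the left is the boundary inclusion of the Fulton--MacPherson model of $E_n(j)$, and on the right is the map from $\mathcal P(j)$ to the limit of the $\mathcal P(I)$ over the proper subsets $I\subset\{1,\dots,j\}$. The former is a finite free relative $\Sigma_j$-complex. So the space of maps $E_n^{\le k}\to\mathcal P^{\le k}$ is obtained from the spaces $\mathcal P(j)$ by finitely many pullbacks.

On each component, such pullbacks preserve nilpotence and finite type and commute with completion. Hence $A^k(n)$ has finitely generated homotopy groups, and its completion is the identity component of $\Aut\wh E_n^{\le k}$. By Part 1, the two lifts of $K\to BSG$ to $BA^k(n)$ given by $V$ and $(W,f)$ become homotopic after completion at every prime.

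We conclude by Sullivan's Hasse principle \cite{Su}, whose proof applies equally to lifts. Factor $BA^k(n)\to BSG$ as a tower of principal fibrations with Eilenberg--Mac~Lane fibres. Suppose the two lifts are homotopic at one stage. The obstruction at the next stage lies in the cokernel of a homomorphism from the fundamental group of the space of lifts, which is finitely generated nilpotent, to a finitely generated cohomology group of $K$. The corresponding cokernel for the completed tower is the completion of this one. So the obstruction vanishes in every completion, and is zero. Only finitely many stages matter, since $K$ is finite.
\end{proof}

\subsection{Spherical fibrations}
\label{sec:sph}

To construct operads that do not come from vector bundles, we use $\tau$ as gluing data.

\begin{proof}[Proof of Theorem~\ref{theo:exist}]
Write $Y=BSO(3)$. By Proposition~\ref{prop:galois}(1) and \eqref{eq:paths}, the map $\tau+c_1\colon Y\to\cR_5$ can be based at $(\R^5,\R^5,\mathrm{id})$. It then gives two based maps $Y\to\cT_5$ and a based homotopy between them in $\cK_5$. So the pushout $\cT'$ of
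$$\cT\longleftarrow\Free(Y\vee Y)\xrightarrow{\ \mathrm{fold}\ }\Free(Y)$$
has an $E_\infty$-map to $\cK$. In particular $\cT'_n$ maps to $B\Aut\wh E_n$.

The cofibre of the fold map is $\Sigma Y$. It is $2$-connected, and since $p$ is odd its reduced mod $p$ homology starts in degree $5$. As in the proof of Proposition~\ref{prop:rank}, $\cT'_n$ has fundamental group $\Z/2$ and a filtration with quotients
$$(\cT_{n-5a})_+\wedge(\Sigma Y)^{\wedge a}_{h\Sigma_a}.$$
By \ref{sec:input}(a), the mod $p$ homology of $(\cT'_{n+1},\cT'_n)$, twisted or not, vanishes below degree $(n-5a+1)+5a=n+1$. By the group completion theorem, the map from $\cT'_n$ to its component in $(\cT')^\gp$ is therefore $n$-connected on completed universal covers.

The completed universal cover of that component is the infinite loop space $X$ of the cofibre of
$$(\Sigma^\infty Y)^\wedge_p\xrightarrow{\ \nu\ }g/o\xrightarrow{\ \pi\ }g/top\longrightarrow bstop.$$
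Its map to $\wh{BSG}$ is given by the canonical nullhomotopy on $g/top$. It now suffices to lift the given map $K\to\wh{BSG}$ to $X$. Since $X$ is the pullback of
$$\wh{BSG}\longrightarrow\wh{B(G/\Top)}\longleftarrow\wh{Q\Sigma Y},$$
we must factor the left hand map through the right hand one.

The left hand map factors through $\wh{B(G/O)}$, and so by Lemma~\ref{lem:odd} through the delooping of $\pi\nu$, defined on $\Omega^\infty\Sigma bu=\wh{SU}$. By Proposition~\ref{prop:galois}(1), the maps from $Q\Sigma\C P^\infty$ to $\wh{B(G/\Top)}$ through $SU$ and through $Q\Sigma Y$ agree. So it is enough that $Q\Sigma\C P^\infty\to SU$ has a section, which is well known. Indeed, $\Sigma\C P^\infty\to SU$ has a stable retraction \cite{Mi}. The resulting composite $SU\to Q\Sigma\C P^\infty\to SU$ is the identity on the indecomposables in cohomology, and hence is an equivalence.
\end{proof}

\section{Automorphisms and factorization algebras}
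\label{sec:fact}

\begin{cor}\label{cor:aut}
Let $k\ge2$ and $1\le j\le n-3$. The kernel of $\pi_jSO(n)\to\pi_j\Aut E_n^{\le k}$ is the kernel of the stable $J$-homomorphism, and $\pi_j\Aut E_n^{\le k}\to\pi_j^s$ is split surjective.
\end{cor}

\begin{proof}
For the first statement apply Theorem~\ref{theo:main} over $S^{j+1}$. For the second, let $K$ be a finite $(n-2)$-skeleton of $SG$, let $V=W$ be trivial, and let $f$ be the tautological equivalence. The theorem lifts $K\to SG$ to $\Aut E_n^{\le k}$.
\end{proof}

For instance, the class of Kervaire invariant one in $\pi_6^s$ does not come from $\pi_6\Top$, but for $n\ge9$ it comes from $\pi_6\Aut E_n^{\le k}$ for every $k$.

Now let $\cM$ be the category of $p$-complete spectra, or of chain complexes over a field of characteristic $p$. The coefficients for factorization homology of an $n$-manifold $M$ are the locally constant factorization algebras, which by \cite[\S5.4.5]{HA} form the category
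$$\Alg_{E_M}(\cM)\simeq\lim_{x\in M}\Alg_{E_{T_xM}}(\cM).$$

\begin{cor}\label{cor:fact}
Let $M$ and $N$ be orientable smooth $n$-manifolds, $n\ge3$, having the homotopy type of finite complexes of dimension at most $n-2$.
\begin{enumerate}
\item A homotopy equivalence $M\to N$ covered by a stable equivalence of tangent sphere bundles gives an equivalence $\Alg_{E_M}(\cM)\simeq\Alg_{E_N}(\cM)$, compatible with tensor products and with underlying local systems.
\item If $S(TM)$ is stably fibre homotopy trivial, there is a symmetric monoidal functor $\Alg_{E_n}(\cM)\to\Alg_{E_M}(\cM)$ sending $A$ to an algebra with all stalks equivalent to $A$. Thus $\int_MA$ is defined for every $E_n$-algebra $A$, although $M$ need not be parallelizable. For commutative $A$ it is the higher Hochschild homology of $A$ over $M$.
\end{enumerate}
\end{cor}

\begin{proof}
Mod $p$ equivalences of spaces become equivalences in $\cM$, so $E_V$ and $\wh E_V$ have the same algebras there. Now apply Theorem~\ref{theo:main}(1), in the second case with $W$ trivial and to constant families of algebras. The last assertion holds because the commutative operad is terminal, so that commutative algebras are unaffected by the equivalence of operads.
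\end{proof}

By Atiyah's theorem \cite{At}, every homotopy equivalence $X\to X'$ of closed orientable manifolds preserves the stable tangent sphere bundle. So part 1 applies to $X\times\R^2$ and $X'\times\R^2$ for any fundamental group. It also applies to the punctured manifolds themselves when they are simply connected. At odd primes, Theorem~\ref{theo:exist} supplies a tangent bundle of little discs operads, and with it a category of factorization algebras, for every oriented finite Poincar\'e complex of dimension at least $3$. Its Spivak fibration need not have a topological reduction.

\begin{remark}
We have not proved Theorem~\ref{theo:exist} at the prime $2$; the argument above would need, among other things, a delooping of Priddy's section. Theorem~\ref{theo:main} does give the conclusion at $2$ for an oriented spherical fibration over a complex of dimension at most $n-2$ which is the union of two subcomplexes, on each of which the fibration comes from a vector bundle. We also leave open whether Theorem~\ref{theo:main} holds in dimension $n-1$, and we make no claim that the equivalences in Corollary~\ref{cor:fact}(1) are unique or commute with $\int$.
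\end{remark}

\begin{thebibliography}{HKLRZ}
\small
\bibitem[AP]{AP} J.~F. Adams and S.~B. Priddy, \emph{Uniqueness of $BSO$}, Math. Proc. Cambridge Philos. Soc. \textbf{80} (1976), 475--509.
\bibitem[At]{At} M.~F. Atiyah, \emph{Thom complexes}, Proc. London Math. Soc. \textbf{11} (1961).
\bibitem[AF]{AF} D.~Ayala and J.~Francis, \emph{Factorization homology of topological manifolds}, J. Topol. \textbf{8} (2015).
\bibitem[Be]{Be} J.~C. Becker, \emph{Characteristic classes and $K$-theory}, Lecture Notes in Math. \textbf{428}, Springer, 1974.
\bibitem[BCH]{BCH} P.~Boavida de Brito, J.~Cirici and G.~Horel, \emph{Equivariant formality of the little disks operad}, arXiv:2501.03726.
\bibitem[BH]{BH} P.~Boavida de Brito and G.~Horel, \emph{On the formality of the little disks operad in positive characteristic}, arXiv:1903.09191.
\bibitem[BHK]{BHK} P.~Boavida de Brito, G.~Horel and D.~Kosanovi\'c, \emph{An algebro-geometric model for the configuration category}, arXiv:2411.06934.
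\bibitem[BW]{BW} P.~Boavida de Brito and M.~Weiss, \emph{Spaces of smooth embeddings and configuration categories}, J. Topol. \textbf{11} (2018).
\bibitem[BM]{BM} G.~Brumfiel and I.~Madsen, \emph{Evaluation of the transfer and the universal surgery classes}, Invent. Math. \textbf{32} (1976), 133--169.
\bibitem[C1]{C1} G.~Carlsson, \emph{Equivariant stable homotopy and Segal's Burnside ring conjecture}, Ann. of Math. \textbf{120} (1984).
\bibitem[C2]{C2} G.~Carlsson, \emph{Equivariant stable homotopy and Sullivan's conjecture}, Invent. Math. \textbf{103} (1991).
\bibitem[DT]{DT} B.~I. Dundas and A.~Tenti, \emph{Higher Hochschild homology is not a stable invariant}, arXiv:1612.05175.
\bibitem[FQ]{FQ} M.~Freedman and F.~Quinn, \emph{Topology of $4$-manifolds}, Princeton Univ. Press, 1990.
\bibitem[Fr]{Fr} E.~M. Friedlander, \emph{The infinite loop Adams conjecture via classification theorems for $\mathcal F$-spaces}, Math. Proc. Cambridge Philos. Soc. \textbf{87} (1980).
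\bibitem[GW]{GW} F.~G\"oppl and M.~Weiss, \emph{A spectral sequence for spaces of maps between operads}, Algebr. Geom. Topol. \textbf{24} (2024).
\bibitem[HKLRZ]{HKLRZ} A.~Hedenlund, S.~Klanderman, A.~Lindenstrauss, B.~Richter and F.~Zou, \emph{Loday constructions on twisted products and on tori}, arXiv:2002.00715.
\bibitem[Ho]{Ho} G.~Horel, \emph{Profinite completion of operads and the Grothendieck--Teichm\"uller group}, arXiv:1504.01605.
\bibitem[KW]{KW} A.~Khoroshkin and T.~Willwacher, \emph{Real models for the framed little $n$-disks operads}, arXiv:1705.08108.
\bibitem[KS]{KS} R.~Kirby and L.~Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Studies \textbf{88}, 1977.
\bibitem[LR]{LR} A.~Lindenstrauss and B.~Richter, \emph{Stability of Loday constructions}, arXiv:1905.05619.
\bibitem[Lu]{HA} J.~Lurie, \emph{Higher algebra}, 2017.
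\bibitem[MM]{MM} I.~Madsen and R.~J. Milgram, \emph{The classifying spaces for surgery and cobordism of manifolds}, Ann. of Math. Studies \textbf{92}, 1979.
\bibitem[Ma]{Ma} M.~A. Mandell, \emph{$E_\infty$ algebras and $p$-adic homotopy theory}, Topology \textbf{40} (2001).
\bibitem[Mi]{Mi} H.~Miller, \emph{Stable splittings of Stiefel manifolds}, Topology \textbf{24} (1985).
\bibitem[Pr]{Pr} S.~Priddy, \emph{Homotopy splittings involving $G$ and $G/O$}, Comment. Math. Helv. \textbf{53} (1978).
\bibitem[SGA4]{SGA} M.~Artin, A.~Grothendieck and J.-L. Verdier, \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas}, Tome 3, Lecture Notes in Math. \textbf{305}, Springer, 1973.
\bibitem[St]{Stab} \emph{Stability of the Loday construction for $H\F_p$}, preprint, arXiv:2612.22119.
\bibitem[Su]{Su} D.~Sullivan, \emph{Genetics of homotopy theory and the Adams conjecture}, Ann. of Math. \textbf{100} (1974).
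\bibitem[Ya]{Ya} E.~Yal\c c\i n, \emph{An induction theorem for the unit groups of Burnside rings of $2$-groups}, J. Algebra \textbf{289} (2005).
\bibitem[Zh]{Zha} J.~Zha, \emph{Iterated topological Hochschild homology of $\F_p$ at odd primes}, arXiv:2610.05137.
\end{thebibliography}
\end{document}
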